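\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\pa}{\partial}
\newcommand{\ii}{{\rm i}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\ba}{\mathbf a}
\newcommand{\tV}{\mathtt V}
\newcommand{\tb}{\mathtt b}
\newcommand{\tc}{\mathtt c}
\newcommand{\tp}{\mathtt p}
\newcommand{\ad}{{\rm ad}}
\newcommand{\co}[1]{[\![#1]\!]}

\begin{document}

\title[Nekhoroshev type lifespans for water waves]{Nekhoroshev type lifespans\\ for periodic gravity-capillary water waves}
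\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the gravity-capillary water waves equations on the circle, with any depth and any constant vorticity. For almost every surface tension we prove that all analytic or Gevrey data of size $\e$ give solutions which remain of size $\e$, in Sobolev norms, for times $\exp\big(c|\log\e|^{3/2}/(\log|\log\e|)^{1/2}\big)$. The lifespan known so far was $c_N\e^{-N}$ for each fixed $N$. For data with finitely many Fourier modes we reach the time $\exp(c|\log\e|^2/\log|\log\e|)$. A correction of size $\e^{3/2}$ turns each such datum into one with a stretched exponential lifespan.

The proof combines $(1)$ a Birkhoff normal form of growing order, which is bounded and symplectic although the equations are quasilinear, and $(2)$ a reduction to constant coefficients of fixed order, which shows that the high frequencies grow at most polynomially in time.
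\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study a two dimensional ideal fluid with constant vorticity $\gamma\in\R$, subject to gravity $g>0$ and surface tension $\kappa>0$. At time $t$ it fills the region
\[
\{(x,y)\in\T\times\R:\ -\mathtt h<y<\eta(t,x)\},\qquad \T:=\R/2\pi\Z,\qquad \mathtt h\in(0,+\infty].
\]
The velocity is $(-\gamma y,0)+\nabla\phi$, where $\phi$ is harmonic and $\phi_y\to0$ as $y\to-\mathtt h$. Let $\psi$ be the trace of $\phi$ on the free surface, and let $G(\eta)\psi:=(\phi_y-\eta_x\phi_x)|_{y=\eta}$ be the Dirichlet-Neumann operator. In the formulation of Zakharov \cite{Zak}, Craig-Sulem \cite{CS} and Wahl\'en \cite{Wa}, the motion is governed by
\begin{equation}\label{WW}
\begin{cases}
\eta_t=G(\eta)\psi+\gamma\eta\eta_x,\\[1mm]
\psi_t=-g\eta-\dfrac{\psi_x^2}{2}+\dfrac{(\eta_x\psi_x+G(\eta)\psi)^2}{2(1+\eta_x^2)}
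+\kappa\Big(\dfrac{\eta_x}{\sqrt{1+\eta_x^2}}\Big)_x+\gamma\eta\psi_x+\gamma\pa_x^{-1}G(\eta)\psi .
\end{cases}
\end{equation}
Here $\pa_x^{-1}$ is the Fourier multiplier $(\ii j)^{-1}$, set to zero on constants. The mean of $\eta$ is conserved and we take it to be zero, while $\psi$ is defined modulo constants. The unknown $U:=(\eta,\psi)$ thus belongs to
\[
X^s:=H_0^{s+\frac14}(\T;\R)\times\dot H^{s-\frac14}(\T;\R),
\]
and we represent $\psi$ by a function of zero mean.

In the variables $\eta$ and $\tilde\psi:=\psi-\frac\gamma2\pa_x^{-1}\eta$, system \eqref{WW} reads $\eta_t=\nabla_{\tilde\psi}H$, $\tilde\psi_t=-\nabla_\eta H$, where
\begin{equation}\label{Ham}
H=\frac12\int_\T\big(\psi\,G(\eta)\psi+g\eta^2\big)dx+\kappa\int_\T\big(\sqrt{1+\eta_x^2}-1\big)dx+\frac\gamma2\int_\T\Big(\frac\gamma3\eta^3-\psi_x\eta^2\Big)dx,
\end{equation}
see \cite{Wa,BMM}. For $j\in\Z\setminus\{0\}$ let $G_j:=j\tanh(\mathtt hj)$, with $G_j:=|j|$ if $\mathtt h=+\infty$, and set
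\begin{equation}\label{freq}
\Omega^0_j:=\Big(G_j\Big(g+\kappa j^2+\frac{\gamma^2G_j}{4j^2}\Big)\Big)^{\frac12},\qquad
\Omega_j:=\Omega_j^0+\frac{\gamma G_j}{2j},\qquad \Lambda_j:=\Big(\frac{G_j}{\Omega_j^0}\Big)^{\frac12}.
\end{equation}
We take Fourier coefficients in the basis $e^{\ii jx}/\sqrt{2\pi}$. The complex coordinates and the \emph{super-actions} are
\begin{equation}\label{uj}
u_j:=\frac1{\sqrt2}\big(\Lambda_j^{-1}\eta_j+\ii\Lambda_j\tilde\psi_j\big),\qquad J_k:=|u_k|^2+|u_{-k}|^2,\quad k\ge1 .
\end{equation}
Then \eqref{WW} becomes $\dot u_j=-\ii\pa_{\bar u_j}H$, and the quadratic part of $H$ is $H_2=\sum_j\Omega_j|u_j|^2$.

The longest lifespan known for general small solutions of \eqref{WW} is due to Berti-Maspero-Murgante \cite{BMM}, after Berti-Delort \cite{BD}. For almost every $\kappa$ and each \emph{fixed} $N$, sufficiently smooth data of size $\e$ live for times $c_N\e^{-N}$. The authors of \cite{BMM} ask what happens, over longer times, to the solutions which do not lie on KAM tori. For semilinear equations with Gevrey data, polynomial times can be upgraded to sub-exponential ones, in the spirit of Nekhoroshev's theorem. In this paper we obtain such times for the quasilinear system \eqref{WW}.

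\subsection{Main results}
We denote by $\Pi_{\le M}$ and $\Pi_{>M}$ the projectors on the Fourier modes $|j|\le M$ and $|j|>M$, and we write
\[
L:=\log(1/\e).
\]

\begin{theorem}{\bf (Sub-exponential lifespan)}\label{thm1}
Let $g>0$, $\mathtt h\in(0,+\infty]$ and $\gamma\in\R$. There is a set $\cK\subset(0,+\infty)$ of measure zero such that, for every $\kappa\in(0,+\infty)\setminus\cK$, there is $s_0>0$ with the following property. For all $\lambda>0$, $\theta\in(0,1]$ and $s\ge s_0$ there are $\e_0,c,C>0$ such that, if
\begin{equation}\label{gevrey}
\|e^{\lambda|D|^\theta}U_0\|_{X^0}\le\e\le\e_0,
\end{equation}
then \eqref{WW} has a unique solution $U\in C^0([-T_\e,T_\e];X^s)$ with $U(0)=U_0$, where
\begin{equation}\label{time1}
T_\e\ge\exp\Big(c\,\frac{L^{3/2}}{(\log L)^{1/2}}\Big).
\end{equation}
Moreover, for $|t|\le T_\e$,
\begin{equation}\label{bounds}
\|U(t)\|_{X^s}\le C\e,\qquad \sum_{k\ge1}k^{2s}\big(\sqrt{J_k(t)}-\sqrt{J_k(0)}\big)^2\le C\e^3 .
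\end{equation}
\end{theorem}

Longer times are available when only finitely many modes are excited initially.

\begin{theorem}{\bf (Data with finitely many modes)}\label{thm2}
Let $\kappa\notin\cK$, $k_0\in\N$ with $k_0\geq1$, and $s\ge s_0$ with $s-\frac34\in\N$. There are $\e_0,c,C,\mathfrak a>0$ such that the following holds whenever $U_0=\Pi_{\le k_0}U_0$ and $\|U_0\|_{X^s}\le\e\le\e_0$.
\begin{itemize}
\item[(1)] The solution with datum $U_0$ exists and satisfies \eqref{bounds} for $|t|\le\exp(cL^2/\log L)$.
\item[(2)] There is $U_*$ with $\|U_*-U_0\|_{X^s}\le\e^{3/2}$ such that every solution with
\[
\|U(0)-U_*\|_{X^s}\le\exp(-\e^{-\mathfrak a})
\]
exists and satisfies \eqref{bounds} for $|t|\le\exp(c\,\e^{-\mathfrak a})$.
\end{itemize}
\end{theorem}

We make some comments on these statements.
\begin{enumerate}
\item Theorem \ref{thm1} applies to \emph{all} the data in a Gevrey ball, or in an analytic ball if $\theta=1$. No parity is imposed, and $\cK$ does not depend on the datum. To our knowledge, \eqref{time1} is the first explicit super-polynomial lifespan for general small periodic water waves.

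\item The time \eqref{time1} is the one that Yu-Li \cite{YL} recently obtained for \emph{semilinear} equations with one scalar parameter. They also showed that it is sharp in a class of semilinear Hamiltonians whose small divisors obey bounds of the type \eqref{dioph}. We do not claim that it is sharp for \eqref{WW}.

\item The solution is controlled in any prescribed Sobolev norm, with $c$ depending on $s$. We do not prove that its Gevrey norm stays small, and global existence remains open.

\item Unlike KAM theorems, Theorem \ref{thm2}-(2) excludes no amplitudes.
\end{enumerate}

From the Cauchy theory we need only the next statement, which is contained in the case $N=0$ of \cite[Theorem 1.1]{BMM}.

\begin{theorem}{\bf (Local existence \cite{BMM})}\label{thm:local}
For $\kappa$ outside a set $\cK_0$ of measure zero there is $s_0$ such that, for all $s\ge s_0$, there are $\e_{\rm loc},T_{\rm loc}>0$ for which every datum with $\|U_0\|_{X^s}\le\e_{\rm loc}$ gives a unique classical solution of \eqref{WW} in $C^0([-T_{\rm loc},T_{\rm loc}];X^s)$.
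\end{theorem}

\subsection{Literature}
We only discuss the periodic problem, and refer to \cite{Be} for a recent survey.

\smallskip
\emph{Polynomial lifespans.} Irrotational gravity-capillary waves live for times $\e^{-2}$ for all values of the parameters \cite{BFF}. The time $c_N\e^{-N}$ was obtained in \cite{BD} for even irrotational waves and in \cite{BMM} in general. Delort \cite{De} had proved it earlier for quasilinear Klein-Gordon equations. For pure gravity waves in deep water the lifespan is at least $c\e^{-3}$ \cite{BFP}, and longer polynomial times for restricted data are obtained in \cite{HXC}. For two dimensional interfaces see \cite{FMM}.

\smallskip
\emph{Nekhoroshev type estimates.} Bambusi \cite{Ba} proved exponentially long stability near finite dimensional approximate tori of semilinear equations. Theorem \ref{thm2}-(2) is a quasilinear counterpart of that result. Bourgain \cite{Bo} singled out the time $\exp(cL^2/\log L)$ for equations with infinitely many parameters. Sub-exponential times for semilinear equations were proved by Faou-Gr\'ebert \cite{FG} and Biasco-Massetti-Procesi \cite{BMP} and, with a single parameter, by Feola-Massetti \cite{FM1,FM2} and Yu-Li \cite{YL}. A derivative Schr\"odinger equation is treated in \cite{CMW}. Liu-Xiang \cite{LX} obtained such times for most small solutions of the Kirchhoff equation, which is quasilinear but has coefficients independent of $x$.

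\smallskip
\emph{Quasi-periodic solutions.} Special global solutions of \eqref{WW}, periodic or quasi-periodic in time, are constructed in \cite{AB,BM,BFM}.

\subsection{Strategy of the proof}
Times $\e^{-cr}$ require a normal form of order $r$, and for \eqref{time1} the order must grow as $\e\to0$. In \cite{BD,BMM} the normal form is preceded by a paradifferential reduction whose length grows with $r$. We arrange that the reduction to constant coefficients does not depend on $r$ at all.

\medskip
{\it Step 1: Reduction to constant coefficients.} In Section \ref{sec:high} we differentiate the equations, introduce a good unknown and pass to normalized arclength. Explicit correctors then cancel all the terms of top order in the energy identity. The resulting inequality \emph{gains half a derivative}. Hence a high frequency tail of size $\mu$ in $L^2$ has size at most about $t^{2s}\mu$ in $X^s$.

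\medskip
{\it Step 2: A bounded Birkhoff normal form.} It remains to keep the tail small in $L^2$. Monomials $u_j\bar u_k\times(\text{low modes})$, with $j$ and $k$ large, preserve its $L^2$ norm, so they need not be removed. The monomials which change this norm and have at most two high indices have a divisor of size $|j|^{3/2}$ when their largest index $j$ is very large. This compensates exactly the order of the equations. In Section \ref{sec:BNF} we exploit this to build a normal form of any order, with bounded generators and explicit constants.

\medskip
{\it Step 3: Bootstrap.} In Section \ref{sec:long} we take $\mu=\e^{r/4}$. Step 2 keeps the tail of size $\mu$ in $L^2$ as long as it is of size $\mu^{3/4}$ in $X^s$. Step 1 returns the latter bound for times up to a small negative power of $\mu$. We then optimize in $r$.

\medskip
Several ingredients have precedents. Controlling low modes by a normal form, and high modes by their $L^2$ norm and by polynomial growth, is the method of Bernier-Faou-Gr\'ebert \cite{BFG} and Bambusi-Bernier-Gr\'ebert-Imekraz \cite{BBGI} for semilinear equations. Berti-Feola-Pusateri \cite{BFP} derive energy estimates by non-symplectic conjugations and take the conservation laws from a separate Hamiltonian normal form. We use the same division of tasks, but link the two parts through the size of the tail instead of identifying two normal forms. The good unknown comes from \cite{La,AM}, and the arclength variable from \cite{HLS,AB,BD}. For polynomial bounds by modified energies see \cite{PTV}. Our norm on Taylor coefficients is a weighted version of those in \cite{FG,YL}.

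\section{Functional setting and complex form of the equations}\label{sec:setting}

The purpose of this section is to bound the Taylor coefficients of $H$. We write $A\lesssim B$ if $A\le CB$, with $C$ depending only on $g,\mathtt h,\gamma,\kappa,s$, and $A\simeq B$ if $A\lesssim B\lesssim A$. By \eqref{freq} every $\Omega_j$ is positive, and
\begin{equation}\label{asym}
\Omega_j\simeq|j|^{\frac32},\qquad\Lambda_j\simeq|j|^{-\frac14}.
\end{equation}

\noindent{\bf Phase spaces.} For an index $a=(j,\s)\in(\Z\setminus\{0\})\times\{\pm1\}$ we set $\bar a:=(j,-\s)$, $|a|:=|j|$ and $\xi(a):=\s j$. To $U$ we associate the sequence $z_{(j,+)}:=u_j$, $z_{(j,-)}:=\bar u_j$. Such sequences are called \emph{real}. On all complex sequences we use the norms
\[
\|z\|_s^2:=\frac12\sum_a|a|^{2s}|z_a|^2,\qquad \|z\|_\cW:=\sum_a|a|^{\frac34}|z_a| .
\]
Thus $\|z\|_0\le\|z\|_\cW\lesssim\|z\|_2$ and $\|z\|_s\simeq\|U\|_{X^s}$. We identify $U$ with $z$. The derivative $\pa_x$ acts on $z_a$ as multiplication by $\ii\xi(a)$. We denote by $B_\rho$ the open ball of radius $\rho$ in the complex Banach space $\cW$.

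\smallskip
\noindent{\bf Hamiltonians.} For a tuple $\ba=(a_1,\dots,a_m)$ with $a_i=(j_i,\s_i)$, we write
\[
z_\ba:=z_{a_1}\cdots z_{a_m},\qquad\langle\ba\rangle:=\max_i|a_i|,\qquad\Omega(\ba):=\sum_i\s_i\Omega_{j_i}.
\]
An entry $a_i$ is \emph{above} $M$ if $|a_i|>M$. By a Hamiltonian we mean a series $F=\sum_{m\ge2}F_m$, with $F_m=\sum_\ba F_\ba z_\ba$ homogeneous of degree $m$, whose coefficients are symmetric and vanish unless $\sum_i\xi(a_i)=0$. It is real if $F_{\bar\ba}=\overline{F_\ba}$. We set
\[
\co{F_m}:=\sup_\ba|F_\ba|\prod_{i=1}^m|a_i|^{-\frac34},\qquad |F|_\rho:=\sum_m\co{F_m}\rho^m .
\]
If $|F|_\rho<\infty$, then $F$ is holomorphic on $B_\rho$. Its vector field $(X_F)_a:=-\ii\s\,\pa F/\pa z_{\bar a}$ satisfies
\begin{equation}\label{sympl}
\varpi(X_F,\cdot)=dF,\qquad\text{where}\quad\varpi(z,z'):=\ii\sum_a\s z_az'_{\bar a}.
\end{equation}

\begin{lemma}{\bf (Analyticity)}\label{lem:anal}
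There is $\rho_0>0$ such that $|H|_{\rho_0}<\infty$.
\end{lemma}

\begin{proof}
By \eqref{uj} and \eqref{asym}, a sequence $z\in\cW$ defines complex valued functions with $\|\eta\|_{W^{1,\infty}}+\|\psi\|_{H^{1/2}}\lesssim\|z\|_\cW$. All the terms of \eqref{Ham} other than $\int\psi G(\eta)\psi$ are therefore holomorphic and bounded on a ball of $\cW$.

For the remaining term we map the flat strip $\mathcal S:=\T\times(-\mathtt h,0)$ onto the fluid domain by $(x,y)\mapsto(x,y+\chi(y)\eta(x))$. Here $\chi$ is smooth, $\chi(0)=1$, and $\chi(y)=0$ for $y\le-\min(1,\mathtt h)$. Let $\tilde\phi$ be the pull-back of $\phi$. Then
\begin{equation}\label{kin}
\int_\T\psi\,G(\eta)\psi\,dx=\int_{\mathcal S}\nabla\tilde\phi\cdot(I+\mathcal A(\eta))\nabla\tilde\phi\,dxdy,
\end{equation}
where the matrix $\mathcal A(\eta)\in L^\infty(\mathcal S)$ is holomorphic in $\eta$ near $0\in W^{1,\infty}$, and $\mathcal A(0)=0$.

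Let $\mathcal P$ be the orthogonal projector of $L^2(\mathcal S)^2$ onto the gradients of functions vanishing at $y=0$. Let $\phi_0$ be the potential for $\eta=0$, so that $\mathcal P\nabla\phi_0=0$ and $\|\nabla\phi_0\|_{L^2}\lesssim\|\psi\|_{H^{1/2}}$. The boundary value problem for $\tilde\phi$ reads
\[
\nabla\tilde\phi=\nabla\phi_0+\mathcal P\nabla\tilde\phi,\qquad\mathcal P(I+\mathcal A(\eta))\nabla\tilde\phi=0 .
\]
Hence $\nabla\tilde\phi=(I+\mathcal P\mathcal A(\eta))^{-1}\nabla\phi_0$. By a Neumann series, \eqref{kin} is also holomorphic and bounded on a ball of $\cW$.

Cauchy estimates and polarization, which costs a factor $m^m/m!\le e^m$, bound the symmetric $m$-linear form of $H_m$ on $\cW$ by $C^m$. Evaluating it on basis vectors gives $\co{H_m}\le C^m$. The condition $\sum_i\xi(a_i)=0$ follows from translation invariance.
\end{proof}

Consequently the vector field $\cX:=X_H$ of \eqref{WW} has the form
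\begin{equation}\label{Xexp}
\cX(z)_a=\sum_{m\ge1}\ \sum_{\xi(a_1)+\dots+\xi(a_m)=\xi(a)}\cX^a_\ba z_\ba,\qquad|\cX^a_\ba|\le C^m|a|^{\frac34}\prod_{i=1}^m|a_i|^{\frac34}.
\end{equation}
In this sum $|a|\le m\langle\ba\rangle$. Young's inequality $\ell^2*\ell^1\subset\ell^2$ then gives, for $s\ge2$ and $\|z\|_s$ small,
\begin{equation}\label{Xbound}
\|\cX(z)\|_{s-\frac32}\lesssim\|z\|_s,\qquad\|d\cX(z)z'\|_{\varsigma-\frac32}\lesssim\|z'\|_\varsigma\quad\text{for }\tfrac34\le\varsigma\le s-1 .
\end{equation}

\section{Reduction to constant coefficients and high frequency estimates}\label{sec:high}

Our goal here is to show that a tail which is very small in $L^2$ grows at most polynomially in $X^s$. No condition on $\kappa>0$ is needed.

\begin{proposition}{\bf (Polynomial growth of the tail)}\label{prop:high}
Let $s=n+\frac34$ with $n\ge30$ an integer. There are $\e_1,C>0$ with the following property. Let $r,N_0\ge1$ be integers and $N:=rN_0$. If $U\in C^0([0,T];X^s)$ solves \eqref{WW} and
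\[
\|z(t)\|_s\le\e\le\e_1,\qquad\|\Pi_{>N_0}z(t)\|_0\le\mu\qquad\text{on }[0,T],
\]
then, on the same interval,
\[
\|\Pi_{>N}z(t)\|_s\le C\|\Pi_{>N}z(0)\|_s+CN^C(1+t)^{2s}\big(\mu+(C\e)^r\big).
\]
\end{proposition}

\noindent{\bf Notation.} In this section $w:=\Pi_{>N}U$ and
\[
\mathfrak e(t):=N^{s+2}\big(\|w(t)\|_{s-\frac12}+\mu+(C\e)^r\big).
\]
Let $Z^\varsigma:=H^{\varsigma+\frac14}(\T)\times H^{\varsigma-\frac14}(\T)$. We write $F\equiv F'$ if $\|F-F'\|_{Z^{3/4}}\lesssim\mathfrak e$. For scalar equations this refers to the $H^1$ norm in the first component and to the $H^{1/2}$ norm in the second.

An operator has \emph{order} $k$ if it is bounded from $Z^\varsigma$ to $Z^{\varsigma-k}$ for $|\varsigma|\le3$. It is \emph{smoothing} if its entries are bounded from $H^{-7}$ to $H^7$. All these bounds are uniform in $t$ and in the solution. An operator of order $-\frac12$ applied to $\pa_x^nw$ gives a term $\equiv0$. For an operator $\mathcal M$ we set $\mathcal M':=[\pa_x,\mathcal M]$.

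By \eqref{Xbound} we have $\|\pa_t^kz\|_{s-3}\lesssim\e$ for $k=0,1,2$. As $n\ge30$, the variable coefficients below and their time derivatives are therefore bounded in $C^{20}(\T)$.

\subsection{The differentiated equations and the good unknown}

\begin{lemma}\label{lem:diff}
Let $\cL:=d\cX(U)$. Then
\begin{equation}\label{diffeq}
\pa_x^nw_t\equiv\cL\,\pa_x^nw+n\cL'\,\pa_x^{n-1}w .
\end{equation}
\end{lemma}

\begin{proof}
Set $U^\flat:=\Pi_{\le N}U$ and $F:=\cX(U)-\cX(U^\flat)$. Then
\[
w_t=F-\Pi_{\le N}F+\Pi_{>N}\cX(U^\flat).
\]
By \eqref{Xbound}, $\|\Pi_{\le N}F\|_s\le N^{s+\frac34}\|F\|_{-\frac34}\lesssim N^{s+\frac34}\|w\|_{\frac34}\le\mathfrak e$.

A monomial of degree $m$ in $\Pi_{>N}\cX(U^\flat)$ has $rN_0<|a|\le mN$. So either $m>r$, or one of its entries is above $N_0$. We also have $\|\Pi_{>N_0}U^\flat\|_\cW\lesssim N^{5/4}\mu$. Thus \eqref{Xexp} gives
\[
\|\Pi_{>N}\cX(U^\flat)\|_s\lesssim\sum_{m\ge1}C^m(mN)^{s+\frac34}\big(\mathbf 1_{m>r}\,\e^m+m\,\e^{m-1}N^{\frac54}\mu\big)\lesssim\mathfrak e .
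\]

Finally, $\pa_x^nF-\cL\pa_x^nw-n\cL'\pa_x^{n-1}w$ is obtained from \eqref{Xexp} by keeping the tuples with $\langle\ba\rangle>N$ and multiplying their coefficients by
\begin{equation}\label{mult}
\ii^n\Big(\xi^n-\sum_{i:\,|\xi_i|>N}\big(\xi_i^n+n\xi_i^{n-1}(\xi-\xi_i)\big)\Big),\qquad\xi_i:=\xi(a_i),\quad\xi:=\sum_i\xi_i .
\end{equation}
This factor vanishes if $m=1$. If $m\ge2$, order the entries so that $|\xi_1|\ge|\xi_2|\ge\cdots$. Taylor's formula for $\xi^n$ at $\xi_1$ shows that \eqref{mult} is $O(m^n|\xi_1|^{n-2}|\xi_2|^2)$. We apply Young's inequality with the largest frequency in $\ell^2$ and the others in $\ell^1$. In the norm $\|\cdot\|_{3/4}$ the largest frequency carries the power $\frac32+\frac34+n-2=s-\frac12$, and the others carry at most the power $\frac{11}4$. The sum over $m$ converges for small $\e_1$ and is $\lesssim\|w\|_{s-1/2}$.
\end{proof}

Next we compute $\cL$. Define
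\[
B:=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V:=\psi_x-B\eta_x,\qquad\tV:=V-\gamma\eta,\qquad\tc:=(1+\eta_x^2)^{-\frac32}.
\]
By the shape derivative formula of Lannes \cite{La}, the variation of $G(\eta)\psi$ in the direction $(\hat\eta,\hat\psi)$ is
\[
\hat N:=G(\eta)(\hat\psi-B\hat\eta)-(V\hat\eta)_x .
\]
The two components of $\cL(\hat\eta,\hat\psi)$ are thus $\hat N+\gamma(\eta\hat\eta)_x$ and, modulo constants,
\[
-g\hat\eta+B\hat N-V\hat\psi_x+BV\hat\eta_x+\kappa(\tc\hat\eta_x)_x+\gamma\psi_x\hat\eta+\gamma\eta\hat\psi_x+\gamma\pa_x^{-1}\hat N .
\]
Subtracting $B$ times the first from the second, we find
\begin{equation}\label{factor}
\cG\cL=\cL_0\cG,\qquad
\cG:=\begin{pmatrix}1&0\\-B&1\end{pmatrix},\qquad
\cL_0:=\begin{pmatrix}-\pa_x\circ\tV&G(\eta)\\ \kappa\pa_x\circ\tc\,\pa_x-g-\tV B_x&-\tV\pa_x+\gamma\pa_x^{-1}G(\eta)\end{pmatrix},
\end{equation}
up to a smoothing operator with values in the constants. By Lemma \ref{lem:smooth}, $G(\eta)-|D|$ and $G(\eta)'$ are smoothing. Hence $\cL,\cL',\cL_0,\cL_0'$ have order $\frac32$, while $\cG-I$, $\cG'$ and $\pa_t\cG$ have order $-\frac12$.

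Let $\cH:=-\ii\,{\rm sign}(D)$ be the Hilbert transform, so that $|D|=\cH\pa_x$.

\begin{lemma}{\bf (Good unknown)}\label{lem:good}
The pair $Y=(\zeta,\omega):=\cG\,\pa_x^nw+n\cG'\,\pa_x^{n-1}w$ satisfies
\begin{equation}\label{goodsys}
\begin{aligned}
\zeta_t+\tV\zeta_x+(n+1)\tV_x\zeta&\equiv\cH\omega_x,\\
\omega_t+\tV\omega_x+n\tV_x\omega&\equiv\kappa\big(\tc\,\zeta_{xx}+(n+1)\tc_x\zeta_x\big)+\gamma\cH\omega .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Applying $\pa_x^{-1}$ to \eqref{diffeq} gives
\[
\pa_x^{n-1}w_t-\cL\pa_x^{n-1}w\equiv(n-1)\pa_x^{-1}\cL'\pa_x^{n-1}w\equiv0 .
\]
Therefore, by \eqref{diffeq} and \eqref{factor},
\[
Y_t\equiv(\cG\cL)\pa_x^nw+n(\cG\cL)'\pa_x^{n-1}w\equiv\cL_0Y+n\cL_0'\,\cG\pa_x^{n-1}w .
\]
Since $\pa_x(\cG\pa_x^{n-1}w)=Y-(n-1)\cG'\pa_x^{n-1}w$, we deduce $Y_t\equiv\cL_0Y+n\cL_0'\pa_x^{-1}Y$.

We now replace $G(\eta)$ by $|D|$ and note that
\begin{equation}\label{lower}
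\|\zeta\|_{H^{1/2}}+\|\omega\|_{L^2}\lesssim\|w\|_{s-\frac12}\le\mathfrak e .
\end{equation}
So we may drop multiples of $\pa_x^{-1}\zeta$ in both equations, multiples of $\zeta$ in the second one, and smoothing operators applied to $Y$. What remains is \eqref{goodsys}.
\end{proof}

\subsection{Reduction of the highest order}
We introduce the normalized arclength $\al$ of the free surface by
\[
\mathtt l(t):=\frac1{2\pi}\int_\T\sqrt{1+\eta_x^2}\,dx,\qquad\tp:=\frac{\mathtt l}{\sqrt{1+\eta_x^2}},\qquad\al(t,x):=\int_0^x\frac{dx'}{\tp(t,x')} .
\]
For each $t$, the map $x\mapsto\al$ is a diffeomorphism of $\T$ which is $O(\e)$-close to the identity in $C^{20}$. Set
\[
D_t:=\pa_t+\tV\pa_x,\qquad\tb:=D_t\al,\qquad\nu(t):=(\kappa\,\mathtt l^{-3})^{\frac12}.
\]
The function $\tb$ is periodic, and $D_t=\pa_t+\tb\pa_\al$ in the coordinates $(t,\al)$. Direct computation gives
\begin{equation}\label{ident}
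\pa_\al=\tp\,\pa_x,\qquad\tb_\al=\tV_x-\frac{D_t\tp}{\tp},\qquad\kappa\tc=\nu^2\tp^3 .
\end{equation}

\begin{lemma}{\bf (Constant principal part)}\label{lem:const}
In the coordinates $(t,\al)$, the functions
\[
A:=\tp^{n+1}\zeta+n\tp^n\tp_x\,\pa_x^{-1}\zeta,\qquad W:=\tp^n\omega
\]
solve
\begin{equation}\label{AW}
\begin{aligned}
A_t+\tb A_\al+(n+1)\tb_\al A&=|D|W+f_1,\\
W_t+\tb W_\al+n\tb_\al W&=\nu^2A_{\al\al}+\gamma\cH W+f_2,
\end{aligned}
\end{equation}
where $|D|$ and $\cH$ act in the variable $\al$, and $\|f_1\|_{H^1}+\|f_2\|_{H^{1/2}}\lesssim\mathfrak e$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:smooth}, up to smoothing operators, $\cH$ commutes with the coefficients and is the same in the variables $x$ and $\al$. By \eqref{ident}, system \eqref{goodsys} gives
\begin{align*}
\big(D_t+(n+1)\tb_\al\big)(\tp^{n+1}\zeta)&\equiv\tp^{n+1}\cH\omega_x,\\
(D_t+n\tb_\al)W&\equiv\nu^2\big(\tp^{n+3}\zeta_{xx}+3(n+1)\tp^{n+2}\tp_x\zeta_x\big)+\gamma\cH W .
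\end{align*}
The first line of \eqref{goodsys} can be written $\zeta_t\equiv(\cH\omega-\tV\zeta)_x-n\tV_x\zeta$. Since $\zeta$ has zero mean, it follows that $D_t\pa_x^{-1}\zeta\equiv\cH\omega$ in $H^1$. Therefore
\[
\big(D_t+(n+1)\tb_\al\big)A\equiv\tp^{n+1}\cH\omega_x+n\tp^n\tp_x\cH\omega\equiv\cH(\tp W_x)=\cH W_\al,
\]
which is the first equation in \eqref{AW}.

Up to multiples of $\zeta$ and $\pa_x^{-1}\zeta$, we have $A_x=\tp^{n+1}\zeta_x$ and $A_{xx}=\tp^{n+1}\zeta_{xx}+(3n+2)\tp^n\tp_x\zeta_x$. Hence, in $H^{1/2}$,
\[
A_{\al\al}=\tp^2A_{xx}+\tp\tp_xA_x\equiv\tp^{n+3}\zeta_{xx}+3(n+1)\tp^{n+2}\tp_x\zeta_x .
\]
This proves the second equation.
\end{proof}

\subsection{A modified energy}
In this subsection the integrals are in $d\al$ over $\T$. We define
\[
E:=\frac12\int\big(W|D|W+\nu^2A_\al^2\big),\qquad\mathtt f:=\frac{\dot\nu}{2\nu}-\Big(\frac n3+1\Big)\tb_\al,
\]
\[
\mathcal E:=\frac1\nu\Big(E-\Big(\frac{4n}3+1\Big)\int\tb A_\al W+\int\mathtt fAW\Big).
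\]

\begin{lemma}{\bf (Energy estimate with a gain)}\label{lem:energy}
If $\e_1$ is small enough, then $\mathcal E\simeq\|w\|_s^2$ and
\begin{equation}\label{gain}
|\mathcal E(t)-\mathcal E(0)|\lesssim\int_0^t\|w(t')\|_s\,\mathfrak e(t')\,dt' .
\end{equation}
\end{lemma}

\begin{proof}
As functions of $x$, the pairs $(A,W)$ and $\pa_x^nw$ differ by $O(\e\|w\|_s)$ in $H^1\times H^{1/2}$. The norms and the homogeneous seminorms of $H^1$ and $H^{1/2}$ are equivalent in the variables $x$ and $\al$. Since $\tb,\mathtt f=O(\e)$, we obtain $\mathcal E\simeq E\simeq\|w\|_s^2$.

To prove \eqref{gain}, assume first that $A$ and $W$ are smooth in $\al$. We write $\approx$ for equality up to terms bounded by a constant times
\begin{equation}\label{err}
\big(\|A\|_{H^1}+\|W\|_{H^{1/2}}\big)\big(\|A\|_{L^2}+\|W\|_{L^2}+\|f_1\|_{H^1}+\|f_2\|_{H^{1/2}}\big).
\end{equation}
Set $\mathsf P[f]:=\nu^2\int fA_\al^2$ and $\mathsf Q[f]:=\int fW|D|W$. Since $[\tb,\cH]$ is smoothing,
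\begin{equation}\label{comm}
\int\tb W_\al|D|W=\frac12\int W_\al\,[\tb,\cH]W_\al\approx0 .
\end{equation}

We differentiate $E$ using \eqref{AW}. The principal terms $\nu^2\int A_{\al\al}|D|W$ and $\nu^2\int A_\al|D|W_\al$ cancel, and $\int\cH W\,|D|W=0$. Using \eqref{comm} and $\int A_\al(\tb A_\al)_\al=\frac12\int\tb_\al A_\al^2$, we get
\begin{equation}\label{dE}
\frac{dE}{dt}\approx\frac{\dot\nu}\nu\mathsf P[1]-\Big(n+\frac32\Big)\mathsf P[\tb_\al]-n\mathsf Q[\tb_\al].
\end{equation}
In the derivative of $\int\tb A_\al W$, the two transport terms add up to $\int\tb\tb_\al A_\al W\approx0$. Integrating by parts and using \eqref{comm} again,
\begin{equation}\label{dC1}
\frac d{dt}\int\tb A_\al W\approx\int\tb W|D|W_\al+\nu^2\int\tb A_\al A_{\al\al}\approx-\mathsf Q[\tb_\al]-\frac12\mathsf P[\tb_\al].
\end{equation}
In the same way,
\begin{equation}\label{dC2}
\frac d{dt}\int\mathtt fAW\approx\int\mathtt fW|D|W+\nu^2\int\mathtt fAA_{\al\al}\approx\mathsf Q[\mathtt f]-\mathsf P[\mathtt f].
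\end{equation}
We insert \eqref{dE}-\eqref{dC2} in the derivative of $\nu\mathcal E$. The coefficients of $\mathsf P[\tb_\al]$ and $\mathsf Q[\tb_\al]$ are, respectively,
\[
-\Big(n+\frac32\Big)+\frac12\Big(\frac{4n}3+1\Big)+\Big(\frac n3+1\Big)=0,\qquad-n+\Big(\frac{4n}3+1\Big)-\Big(\frac n3+1\Big)=0 .
\]
We are left with
\[
\frac d{dt}(\nu\mathcal E)\approx\frac{\dot\nu}{2\nu}\big(\mathsf P[1]+\mathsf Q[1]\big)=\frac{\dot\nu}\nu E\approx\dot\nu\,\mathcal E ,
\]
that is, $d\mathcal E/dt\approx0$.

In general $(A,W)$ is only continuous with values in $H^1\times H^{1/2}$. We then apply a Friedrichs mollifier in $\al$ to \eqref{AW}. It commutes with the operators on the right hand side. By Friedrichs' lemma, its commutators with the first order operators on the left, applied to $(A,W)$, are bounded in $H^1\times H^{1/2}$ and tend to zero there. So we can pass to the limit in the time integrated estimate. Finally, \eqref{err} is $\lesssim\|w\|_s\mathfrak e$ by \eqref{lower} and Lemma \ref{lem:const}.
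\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{prop:high}}]
Let $\mathcal Y:=\sup_{[0,t]}\|w\|_s$. As $\|w\|_0\le\mu$, interpolation gives $\|w\|_{s-1/2}\le\mathcal Y^{1-\frac1{2s}}\mu^{\frac1{2s}}$ on $[0,t]$. Lemma \ref{lem:energy} yields
\[
\mathcal Y^2\lesssim\|w(0)\|_s^2+tN^{s+2}\,\mathcal Y\big(\mathcal Y^{1-\frac1{2s}}\mu^{\frac1{2s}}+\mu+(C\e)^r\big).
\]
Hence $\mathcal Y\lesssim\|w(0)\|_s+(tN^{s+2})^{2s}\mu+tN^{s+2}(\mu+(C\e)^r)$, as claimed.
\end{proof}

\section{Birkhoff normal form}\label{sec:BNF}

This section is devoted to a normal form of arbitrary order, with explicit dependence on the parameters. We set $\cK:=\cK_0\cup\cK_1$, with $\cK_1$ given by Lemma \ref{lem:dioph} below.

\begin{proposition}{\bf (Bounded Birkhoff normal form)}\label{prop:BNF}
Let $\kappa\notin\cK$. There is $\tau_1\ge1$ such that the following holds for all integers $r\ge3$ and $M,d\ge1$, with
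\begin{equation}\label{rho}
\rho:=(rM)^{-\tau_1d^2}.
\end{equation}
There are holomorphic maps $\Phi,\Psi:B_\rho\to B_{2\rho}$ with $\Phi\circ\Psi=\Psi\circ\Phi={\rm Id}$ on $B_{\rho/2}$. They preserve real sequences and the form $\varpi$, and they commute with translations. Moreover:
\begin{itemize}
\item[(i)] each $\Upsilon\in\{\Phi,\Psi\}$ is $2$-Lipschitz on $B_\rho$ for both $\|\cdot\|_\cW$ and $\|\cdot\|_0$, and
\begin{equation}\label{near}
\|\Upsilon(z)-z\|_\cW\le3\rho^{-1}\|z\|_\cW^2 ;
\end{equation}
\item[(ii)] $H\circ\Phi=H_2+K$, where $K=\sum_{m\ge3}K_m$ and $|K|_\rho\le1$;
\item[(iii)] let $\ba$ have length at most $r$, fewer than $d$ entries above $d$, and at most two entries above $M$. If $K_\ba\ne0$, then one of the following holds:
\begin{itemize}
\item[(a)] no entry is above $M$, and $\sum_{i:\,|j_i|=k}\s_i=0$ for all $k\ge1$;
\item[(b)] exactly two entries are above $M$, and they have opposite signs $\s_i$.
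\end{itemize}
\end{itemize}
\end{proposition}

\subsection{Small divisors}
We use the Vandermonde argument of \cite{BG}. As in \cite{FM1,YL}, we keep track of the number of frequencies involved.

\begin{lemma}{\bf (Non-resonance conditions)}\label{lem:dioph}
For $\kappa$ outside a set $\cK_1$ of measure zero there is $\tau>0$ with the following property. Let $q\ge1$ and $N\ge2$ be integers. Let $(\ell_j)_{0<|j|\le N}$ be integers with $|\ell_j|\le N$, at most $q$ of which are non-zero, such that $\ell_k+\ell_{-k}\ne0$ for some $k$. Then
\begin{equation}\label{dioph}
\Big|\sum_j\ell_j\Omega_j\Big|\ge N^{-\tau q^2}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $q\le2N$ and that $\kappa$ varies in a compact interval $I\subset(0,\infty)$. In this proof the constants depend on $I,g,\mathtt h,\gamma$.

Let $k_1,\dots,k_{q'}$, with $q'\le q$, be the positive integers $k$ for which $\ell_k+\ell_{-k}\ne0$. By \eqref{freq},
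\[
f(\kappa):=\sum_j\ell_j\Omega_j={\rm const}+\sum_{i=1}^{q'}e_i\big(\kappa+\vartheta(k_i)\big)^{\frac12},\qquad\vartheta(k):=\frac g{k^2}+\frac{\gamma^2G_k}{4k^4},
\]
with $\sqrt{G_1}\le|e_i|\le2N^{5/2}$. Both terms of $\vartheta(k)$ are non-increasing in $k$, and $g>0$. So the numbers $x_i:=(\kappa+\vartheta(k_i))^{-1}$ lie in a fixed compact subset of $(0,\infty)$, at mutual distances at least $cN^{-3}$. For $l\ge1$,
\[
f^{(l)}(\kappa)=c_l\sum_ie_ix_i^{l-\frac12},\qquad\tfrac14\le|c_l|\le l! .
\]
Write $\prod_{i\ge2}(x-x_i)=\sum_{l=1}^{q'}b_lx^{l-1}$. Then $\sum_l|b_l|\le C^q$ and
\[
\sum_l\frac{b_l}{c_l}f^{(l)}(\kappa)=e_1x_1^{\frac12}\prod_{i\ge2}(x_1-x_i).
\]
It follows that, on $I$,
\[
\max_{1\le l\le q}|f^{(l)}|\ge2N^{-C_1q},\qquad\max_{1\le l\le q+1}|f^{(l)}|\le N^{C_1q}.
\]
Thus $I$ is a union of at most $N^{C_2q}$ intervals, on each of which $|f^{(l)}|\ge N^{-C_1q}$ for one fixed $l\in\{1,\dots,q\}$.

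On such an interval, let $\mathfrak m$ be the measure of $\{|f|\le t\}$, where $t\le1$. If $\mathfrak m>0$, this set contains points $\kappa_0<\dots<\kappa_l$ with consecutive distances at least $\mathfrak m/(2l)$. The divided difference of $f$ at these points equals $f^{(l)}/l!$ at some intermediate point. Hence $N^{-C_1q}\le t(4l/\mathfrak m)^l$, and so $\mathfrak m\le4qN^{C_1q}t^{1/q}$.

There are at most $N^{5q}$ vectors $\ell$ for given $q$ and $N$. Taking $t=N^{-\tau q^2}$, we find that \eqref{dioph} fails for some $(q,N,\ell)$ on a subset of $I$ of measure at most $\sum_{N\ge2}\sum_{q\ge1}N^{(C_3-\tau)q}$. This sum tends to $0$ as $\tau\to\infty$.
\end{proof}

\begin{lemma}\label{lem:div}
Let $\kappa\notin\cK$. There is $\tau_0$ such that, with $\delta:=(rM)^{-\tau_0d^2}$, every tuple as in Proposition \ref{prop:BNF}-(iii) which satisfies neither (a) nor (b) obeys
\begin{equation}\label{nonres}
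|\Omega(\ba)|\ge\delta\langle\ba\rangle^{\frac32}.
\end{equation}
\end{lemma}

\begin{proof}
The entries above $M$, if there are any, all have the same sign. Let $C_0$ be a large integer. If $\langle\ba\rangle>C_0rM$, then \eqref{asym} gives
\[
|\Omega(\ba)|\ge c\langle\ba\rangle^{\frac32}-CrM^{\frac32}\ge\tfrac c2\langle\ba\rangle^{\frac32}.
\]
Otherwise set $\ell_j:=\sum_{i:\,j_i=j}\s_i$. At most $3d$ of these integers are non-zero. Moreover $\ell_k+\ell_{-k}\ne0$ for some $k$: take $k=\langle\ba\rangle$ if $\langle\ba\rangle>M$, and use the failure of (a) if not. We conclude by Lemma \ref{lem:dioph} with $q=3d$ and $N=C_0rM$.
\end{proof}

\subsection{Birkhoff reductions}
We shall remove only the monomials which satisfy \eqref{nonres}. Their generators belong to the following class. We write $\ad_\chi F:=dF[X_\chi]$.

\begin{lemma}{\bf (Bounded generators)}\label{lem:gen}
Let $\chi$ be a homogeneous Hamiltonian of degree $p\ge3$ such that
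\begin{equation}\label{gen}
|\chi_\ba|\le\beta\langle\ba\rangle^{-\frac32}\prod_i|a_i|^{\frac34}.
\end{equation}
\begin{itemize}
\item[(i)] $\|X_\chi(z)\|_\cW\le2p\beta\|z\|_\cW^{p-1}$. The operator $dX_\chi(z)$ has norm at most $2p^2\beta\|z\|_\cW^{p-2}$, for both $\|\cdot\|_\cW$ and $\|\cdot\|_0$.
\item[(ii)] If the solution of $\dot R=2p\beta R^{p-1}$, $R(0)>0$, exists on $[0,1]$, then for every Hamiltonian $F$
\[
\sum_{k\ge0}\frac1{k!}\,|\ad_\chi^kF|_{R(0)}\le|F|_{R(1)} .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Because $\sum_i\xi(a_i)=0$, one entry of a tuple can take at most two values once the others are fixed.

(i) We have $X_\chi(z)_a=-\ii\s p\sum\chi_{\bar a,a_2,\dots,a_p}z_{a_2}\cdots z_{a_p}$. By \eqref{gen},
\[
|a|^{\frac34}|\chi_{\bar a,a_2,\dots,a_p}|\le\beta\prod_{i\ge2}|a_i|^{\frac34},\qquad|\chi_{\bar a,a_2,\dots,a_p}|\le\beta\prod_{i\ge3}|a_i|^{\frac34}.
\]
The first inequality gives the bounds in $\cW$. The second one and Schur's test give the bound for $\|\cdot\|_0$.

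(ii) The coefficients of $\ad_\chi F_m$ are obtained by symmetrizing $-\ii mp\sum_a\s F_{a,\ba'}\chi_{\bar a,\ba''}$. The contracted index contributes a factor $|a|^{3/2}$, which is cancelled by \eqref{gen}. So $\ad_\chi F_m$ has degree $m+p-2$, and
\[
\co{\ad_\chi F_m}\le2mp\beta\co{F_m}.
\]
By iteration, $|\ad_\chi^kF_m|_R\le\co{F_m}\,(2p\beta R^{p-1}\pa_R)^kR^m$. At $R=R(0)$, the last factor is the $k$-th derivative at $t=0$ of
\[
R(t)^m=R(0)^m\big(1-2p(p-2)\beta R(0)^{p-2}t\big)^{-\frac m{p-2}}.
\]
The Taylor series of this function converges at $t=1$. Summing over $k$ and $m$ proves the claim.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{prop:BNF}}]
For $3\le p\le r+1$ let $\rho_p:=4\rho(1-r^{-2})^{p-3}\in[2\rho,4\rho]$. Set $P^{(3)}:=H-H_2$. By Lemma \ref{lem:anal}, $|P^{(3)}|_{\rho_3}\le C_4\rho^3$ if $\tau_1$ is large. We construct inductively maps $\cF_p:B_{\rho_{p+1}}\to B_{\rho_p}$ and real Hamiltonians $P^{(p+1)}$, vanishing to third order, such that
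\[
(H_2+P^{(p)})\circ\cF_p=H_2+P^{(p+1)}.
\]
The inductive hypothesis is that $P^{(p)}$ has no monomial of degree less than $p$ satisfying \eqref{nonres}, and that
\begin{equation}\label{induct}
|P^{(p)}|_{\rho_p}\le(1+r^{-1})^{p-3}C_4\rho^3\le eC_4\rho^3 .
\end{equation}

\smallskip\noindent
{\sc Homological equation.} Let $p\le r$ and $P:=P^{(p)}$. Let $Q$ be the part of $P_p$ supported on the tuples which satisfy \eqref{nonres}. On these tuples we set $\chi_\ba:=\ii Q_\ba/\Omega(\ba)$, and elsewhere $\chi_\ba:=0$. Then $\chi$ is real and
\[
\ad_\chi H_2=\sum_\ba\ii\,\Omega(\ba)\chi_\ba z_\ba=-Q .
\]
Moreover \eqref{gen} holds with $\beta=\co{P_p}/\delta$. If $\tau_1$ is large enough compared with $\tau_0$, then \eqref{induct} and \eqref{rho} give
\[
2p^2\beta\rho_p^{p-2}\le Cr^2\rho\,\delta^{-1}\le\frac1{2r^2}.
\]
By Lemma \ref{lem:gen}-(i), the flow of $X_\chi$ maps $B_{\rho_{p+1}}$ into $B_{\rho_p}$ for times $|t|\le1$. It is Lipschitz in both norms, with constant $e^{1/(2r^2)}$. We let $\cF_p^{\pm1}$ be the flow at times $\pm1$. Likewise, in Lemma \ref{lem:gen}-(ii) the choice $R(0)=\rho_{p+1}$ gives $R(1)\le\rho_p$.

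\smallskip\noindent
{\sc The new Hamiltonian.} The Taylor expansion of $F\circ\cF_p$ at the origin is $\sum_k\ad_\chi^kF/k!$. Therefore
\[
P^{(p+1)}=\sum_{k\ge0}\frac1{k!}\ad_\chi^k(P-Q)+\sum_{k\ge1}\Big(\frac1{k!}-\frac1{(k+1)!}\Big)\ad_\chi^kQ .
\]
Up to degree $p$ this coincides with $P-Q$. By Lemma \ref{lem:gen}-(ii),
\[
|P^{(p+1)}|_{\rho_{p+1}}\le|P|_{\rho_p}+\co{P_p}\big(\rho_p^p-\rho_{p+1}^p\big)\le(1+pr^{-2})|P|_{\rho_p}.
\]
This closes the induction.

\smallskip\noindent
{\sc Conclusion.} We set
\[
\Phi:=\cF_3\circ\dots\circ\cF_r,\qquad\Psi:=\cF_r^{-1}\circ\dots\circ\cF_3^{-1},\qquad K:=P^{(r+1)}.
\]
All the partial compositions fix the origin and have Lipschitz constant at most $e^{1/(2r)}<2$. So they are defined on $B_\rho$, with values in $B_{2\rho}$. They are compositions of flows of real, translation invariant Hamiltonians, which gives the stated invariances. The map $\Upsilon-{\rm Id}$ vanishes to second order and is bounded by $3\rho$ on $B_\rho$, so the Schwarz lemma gives \eqref{near}. Item (ii) follows from \eqref{induct}, and item (iii) from Lemma \ref{lem:div}.
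\end{proof}

We record two consequences of Proposition \ref{prop:BNF}.

\begin{lemma}{\bf (Tails)}\label{lem:tail}
Let $\Upsilon\in\{\Phi,\Psi\}$ and $\|z\|_\cW\le\rho/2$, and let $\|\cdot\|$ denote either $\|\cdot\|_\cW$ or $\|\cdot\|_0$. For all integers $k,M'\ge1$,
\[
\|\Pi_{>kM'}\Upsilon(z)\|\le2\|\Pi_{>M'}z\|+(\|z\|_\cW/\rho)^k .
\]
\end{lemma}

\begin{proof}
Replacing $z$ by $z':=\Pi_{\le M'}z$ costs at most $2\|\Pi_{>M'}z\|$. Since $\Upsilon$ commutes with translations, the Taylor term of degree $m$ of $\Upsilon(z')$ is supported in $|a|\le mM'$. By Cauchy estimates its norm is at most $2\rho(\|z\|_\cW/\rho)^m$. We sum over $m>k$ and use $\rho\le1/3$.
\end{proof}

\begin{lemma}{\bf (Almost conservation laws)}\label{lem:flux}
Let $z(t)$ be a real solution of class $C^1$ with values in $B_{\rho/8}$. Set $v:=\Psi(z)$ and
\[
\mathcal R_q(M'):=\big(4\rho^{-1}\|\Pi_{>M'}v\|_\cW\big)^q .
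\]
Then, for all $k\ge1$,
\begin{align}
\Big|\frac d{dt}\|\Pi_{>M}v\|_0^2\Big|&\le\mathcal R_{r+1}(0)+\mathcal R_d(d)+\mathcal R_3(M),\label{flux1}\\
\Big|\frac d{dt}J_k(v)\Big|&\le\mathcal R_{r+1}(0)+\mathcal R_d(d)+\mathcal R_2(M).\label{flux2}
\end{align}
\end{lemma}

\begin{proof}
Since $\Phi$ preserves $\varpi$, \eqref{sympl} gives $\varpi(\dot v,\cdot)=d(H_2+K)(v)$ on $\cW$. For $S\subset\Z\setminus\{0\}$ we evaluate this identity on the vector $(\ii\s\mathbf 1_S(j)v_a)_a\in\cW$. We obtain
\begin{equation}\label{charge}
\frac d{dt}\sum_{j\in S}|v_{(j,+)}|^2=\ii\sum_\ba\Big(\sum_{i:\,j_i\in S}\s_i\Big)K_\ba v_\ba .
\end{equation}
We have $\|v\|_\cW\le\rho/4$ and $m\binom mq\le4^m$. So the tuples with at least $q$ entries above $M'$ contribute to \eqref{charge}, in absolute value, at most
\[
\sum_{m\ge q}m\binom mq\co{K_m}\,\|v\|_\cW^{m-q}\|\Pi_{>M'}v\|_\cW^q\le|K|_\rho\,\mathcal R_q(M')\le\mathcal R_q(M').
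\]
We use this with $(q,M')=(r+1,0)$, $(d,d)$ and $(3,M)$. By Proposition \ref{prop:BNF}-(iii), the remaining tuples satisfy (a) or (b). For $S=\{|j|>M\}$ the inner sum in \eqref{charge} vanishes in both cases, which proves \eqref{flux1}. For $S=\{k,-k\}$ it vanishes in case (a), and replacing $(3,M)$ by $(2,M)$ takes care of case (b). This proves \eqref{flux2}.
\end{proof}

\section{Long time existence}\label{sec:long}

We now combine Propositions \ref{prop:high} and \ref{prop:BNF}. We fix $\kappa\notin\cK$, take $s_0\ge31$ as in Theorem \ref{thm:local}, and let $s=n+\frac34\ge s_0$ with $n\in\N$. None of our estimates depends on the direction of time, so we only consider $t\ge0$.

\subsection{The bootstrap argument}

\begin{proposition}{\bf (Main bootstrap)}\label{prop:boot}
There are $r_0,C_*>0$ with the following property. Let $r\ge r_0$, $16\le d\le r$ and $M\ge1$ be integers, let $\Psi$ be the corresponding map of Proposition \ref{prop:BNF}, and let
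\begin{equation}\label{small}
0<\e\le(rM)^{-C_*d^2},\qquad\mu:=\e^{r/4}.
\end{equation}
Assume that the real sequences $z_0$ and $v_0:=\Psi(z_0)$ satisfy
\begin{equation}\label{hyp}
\|z_0\|_s\le\e,\quad\|\Pi_{>r^2M}z_0\|_s\le\mu,\quad\|\Pi_{>M}v_0\|_0\le\mu,\quad\|\Pi_{>d}v_0\|_\cW\le\e^{\frac{3r}{4d}}.
\end{equation}
Then the solution with datum $z_0$ exists in $X^s$ for $|t|\le T:=\e^{-r/(80s)}$, and
\begin{equation}\label{concl}
\|z(t)\|_s\le2\e,\qquad\sum_{k\ge1}k^{2s}\Big(\sqrt{J_k(z(t))}-\sqrt{J_k(z_0)}\Big)^2\le\e^3 .
\end{equation}
\end{proposition}

\begin{proof}
Let $N:=r^2M$. By \eqref{rho} and \eqref{small}, we can choose $C_*$ so large that
\begin{equation}\label{absorb}
\rho^{-1}\le\e^{-\frac1{16}},\qquad(rN)^{s+2}\le\e^{-\frac1{16}},\qquad C\le\e^{-\frac1{16}}
\end{equation}
for each of the constants $C$ below, and so that $2\e\le\min(\e_1,\e_{\rm loc})$. In particular $4\|z\|_\cW/\rho\le\e^{3/4}$ whenever $\|z\|_\cW\le C\e$.

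We write $O_*(\mu^b)$ for a quantity bounded by $\e^{-C'}\mu^b$, with $C'$ independent of $r,d,M,\e$. We choose $r_0$ so large that $\e^{-C'}\le\mu^{-1/20}$ for the finitely many $C'$ which occur. Note that $T\le\mu^{-1/20}$ and $T^{2s}=\mu^{-1/10}$.

Suppose that the solution exists on $[0,T']$, with $T'\le T$, and that there $z$ and $v:=\Psi(z)$ satisfy
\begin{equation}\label{BS}
\begin{gathered}
\|z\|_s\le2\e,\qquad\|\Pi_{>N}z\|_s\le\mu^{\frac34},\\
\|\Pi_{>M}v\|_0\le2\mu,\qquad\max_{k\le M}|J_k(v)-J_k(v_0)|\le\mu .
\end{gathered}
\end{equation}
These inequalities are strict at $t=0$. We show that they are strict on $[0,T']$ and that \eqref{concl} holds there. The proposition then follows by continuity and Theorem \ref{thm:local}.

\smallskip\noindent
{\it Step 1: Tails of $v$ in $\cW$.} Lemma \ref{lem:tail} gives $\|\Pi_{>rN}v\|_\cW\le C\mu^{3/4}+\mu^3$. By the Cauchy-Schwarz inequality, the modes $M<|a|\le rN$ contribute at most $C(rN)^2\mu$. Hence
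\[
\|\Pi_{>M}v\|_\cW=O_*(\mu^{\frac34}).
\]
For real $v$, the sum $\sum_{|a|=k}|v_a|$ lies between $2\sqrt{J_k(v)}$ and $2\sqrt{2J_k(v)}$. Using the last bound in \eqref{BS}, and then $d\ge16$, we get
\[
\|\Pi_{>d}v\|_\cW\le\sqrt2\,\|\Pi_{>d}v_0\|_\cW+O_*(\mu^{\frac12})\le2\e^{\frac{3r}{4d}}.
\]

\smallskip\noindent
{\it Step 2: Almost conserved quantities.} By Step 1, \eqref{absorb} and $d\le r$,
\[
\mathcal R_{r+1}(0)\le\mu^3,\qquad\mathcal R_d(d)\le(8/\rho)^d\e^{\frac{3r}4}\le\mu^{\frac52},\qquad\mathcal R_3(M)=O_*(\mu^{\frac94}),\qquad\mathcal R_2(M)=O_*(\mu^{\frac32}).
\]
Integrating \eqref{flux1} and \eqref{flux2} in time, we obtain
\[
\|\Pi_{>M}v\|_0^2\le\mu^2+\mu^{\frac94-\frac1{10}}<4\mu^2,\qquad|J_k(v)-J_k(v_0)|\le\mu^{\frac32-\frac1{10}}<\mu\quad\text{for all }k\ge1 .
\]

\smallskip\noindent
{\it Step 3: The tail of $z$ in $X^s$.} Lemma \ref{lem:tail}, applied to $z=\Phi(v)$, gives $\|\Pi_{>rM}z\|_0\le5\mu$. Proposition \ref{prop:high} with $N_0=rM$ then yields
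\[
\|\Pi_{>N}z\|_s\le C\mu+CN^C(1+T)^{2s}\big(5\mu+(C\e)^r\big)=O_*(\mu^{\frac9{10}}),
\]
which is less than $\mu^{3/4}$.

\smallskip\noindent
{\it Step 4: The low modes of $z$.} By \eqref{near} and \eqref{absorb}, $\|z-v\|_0\le\e^{15/8}$ on $[0,T']$. Together with Step 2 this gives
\[
\big|\sqrt{J_k(z)}-\sqrt{J_k(z_0)}\big|\le2\e^{\frac{15}8}+\mu^{\frac12}\le3\e^{\frac{15}8}.
\]
We use this bound for $k\le N$, and Step 3 for $k>N$. The sum in \eqref{concl} is then at most $9N^{2s+1}\e^{15/4}+4\mu^{3/2}\le\e^3$. By the triangle inequality, $\|z\|_s\le\e+\e^{3/2}<2\e$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Increasing $s$, we may assume that $s-\frac34\in\N$. By \eqref{gevrey}, after replacing $\e$ by a fixed multiple of it, we have
\[
\|z_0\|_s\le\e,\qquad\|\Pi_{>M_0}z_0\|_s\le e^{-\lambda M_0^\theta/2}\quad\text{for all }M_0\ge1 .
\]
For a small constant $c_1>0$ we choose
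\[
r=d:=\Big\lfloor c_1\Big(\frac L{\log L}\Big)^{\frac12}\Big\rfloor,\qquad M_0:=\Big\lceil\Big(\frac{2rL}\lambda\Big)^{\frac1\theta}\Big\rceil,\qquad M:=rM_0 .
\]
Then $\log(rM)\le C(\lambda,\theta)\log L$. So \eqref{small} holds if $c_1$ is small, and $r\ge\max(r_0,16)$ if $\e$ is small.

We check \eqref{hyp}. The second condition follows from $\|\Pi_{>M_0}z_0\|_s\le\e^r$. By Lemma \ref{lem:tail},
\[
\|\Pi_{>M}v_0\|_0\le2\e^r+\e^{3r/4}\le\mu .
\]
The last condition holds because $d=r$ and $\|v_0\|_\cW\le C\e\le\e^{3/4}$. Proposition \ref{prop:boot} now gives \eqref{bounds} up to the time $\exp(rL/(80s))$, which is \eqref{time1}. \qed

\subsection{Proof of Theorem \ref{thm2}}
After replacing $\e$ by a fixed larger multiple of it, we may assume $\|z_0\|_s\le\e/2$.

\smallskip\noindent
{\it Proof of (1).} We choose
\[
k:=\Big\lfloor c_1\Big(\frac L{\log L}\Big)^{\frac12}\Big\rfloor,\qquad d:=kk_0,\qquad r:=kd,\qquad M:=rk_0 .
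\]
Then \eqref{small} holds if $c_1$ is small, depending on $k_0$. Since $\Pi_{>k_0}z_0=0$, Lemma \ref{lem:tail} gives
\[
\|\Pi_{>d}v_0\|_\cW\le\e^{\frac{3k}4}=\e^{\frac{3r}{4d}},\qquad\|\Pi_{>M}v_0\|_0\le\e^{\frac{3r}4}\le\mu .
\]
Thus Proposition \ref{prop:boot} applies for small $\e$. As $r\ge cL/\log L$, it gives the time $\exp(cL^2/\log L)$.

\smallskip\noindent
{\it Proof of (2).} We choose
\[
d=M:=\max(k_0,16),\qquad\mathfrak a:=\frac1{2C_*d^2},\qquad r:=\lfloor\e^{-\mathfrak a}/L\rfloor .
\]
Then \eqref{small} holds for small $\e$, and $\exp(-\e^{-\mathfrak a})\le\e^r$. Let $U_*$ correspond to the real sequence $z_*:=\Pi_{\le rM}\Phi(z_0)$. By \eqref{near}, \eqref{absorb} and Lemma \ref{lem:tail},
\[
\|z_*-z_0\|_s\le C(rM)^s\rho^{-1}\e^2\le\e^{\frac74},\qquad\|z_*-\Phi(z_0)\|_\cW\le\e^{\frac{3r}4}.
\]
The first bound gives the required estimate of $U_*-U_0$.

Now let $\tilde z_0$ be any real sequence with $\|\tilde z_0-z_*\|_s\le C\e^r$. Then $\|\tilde z_0\|_s\le\e$ and $\|\Pi_{>r^2M}\tilde z_0\|_s\le\mu$. Since $\Psi$ is Lipschitz and $\Psi(\Phi(z_0))=z_0=\Pi_{\le M}z_0$, we also have
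\[
\|\Pi_{>M}\Psi(\tilde z_0)\|_\cW\le C\e^{\frac{3r}4}\le\mu\le\e^{\frac{3r}{4d}}.
\]
So $\tilde z_0$ satisfies \eqref{hyp}. Proposition \ref{prop:boot} gives \eqref{bounds} up to the time $\exp(rL/(80s))\ge\exp(c\,\e^{-\mathfrak a})$. \qed

\appendix
\section{Smoothing operators}

The following facts, used in Section \ref{sec:high}, are classical (see for instance \cite{BM}). We prove them in the finite regularity that we need.

\begin{lemma}\label{lem:smooth}
Let $f$ be bounded in $C^{20}(\T)$, and let $\eta$ and $\al-{\rm id}$ be small in $C^{20}(\T)$. Denote by $\cH_\al$ the Hilbert transform in the variable $\al$. Then the operators
\[
[\cH,f],\qquad\cH-\cH_\al,\qquad G(\eta)-|D|
\]
are uniformly bounded from $H^{-8}(\T)$ to $H^8(\T)$.
\end{lemma}

\begin{proof}
The kernel of $\cH$ is $\frac1{2\pi}\,{\rm p.v.}\cot\frac{x-x'}2$. The first two operators thus have the kernels
\[
\frac{f(x')-f(x)}{2\pi}\cot\frac{x-x'}2,\qquad\frac1\pi\,\pa_{x'}\log\frac{\sin\frac12(\al(x)-\al(x'))}{\sin\frac12(x-x')} .
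\]
Both are bounded in $C^{18}(\T^2)$, which proves the claim for these operators.

For the third one, let $\psi$ be smooth and set $\Gamma(x):=x+\ii\eta(x)$. The function $F:=\phi_x-\ii\phi_y$ is holomorphic and periodic in the fluid, and
\[
\mathtt q(x):=F(\Gamma(x))\,\Gamma'(x)=\psi_x-\ii G(\eta)\psi .
\]
If $\mathtt h=+\infty$, then $F$ decays as $y\to-\infty$. If $\mathtt h<+\infty$, then $F$ is real on the bottom, and it extends by reflection down to the curve $\Gamma^*:=\overline\Gamma-2\ii\mathtt h$. The periodic Cauchy formula and the Plemelj relation give
\[
\mathtt q(x)=\frac{\Gamma'(x)}{2\pi\ii}\Big({\rm p.v.}\!\int_\T\cot\frac{\Gamma(x)-\Gamma(x')}2\,\mathtt q(x')\,dx'-\int_\T\cot\frac{\Gamma(x)-\Gamma^*(x')}2\,\overline{\mathtt q(x')}\,dx'\Big).
\]
The last integral is absent in infinite depth, and it has a non-singular kernel otherwise. Moreover
\[
\Gamma'(x)\cot\frac{\Gamma(x)-\Gamma(x')}2=\cot\frac{x-x'}2+2\,\pa_x\log\frac{\sin\frac12(\Gamma(x)-\Gamma(x'))}{\sin\frac12(x-x')} .
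\]
Hence $\mathtt q=-\ii\cH\mathtt q+\mathcal T_1\mathtt q+\mathcal T_2\bar{\mathtt q}$, where $\mathcal T_1$ and $\mathcal T_2$ have kernels bounded in $C^{18}(\T^2)$. Taking imaginary parts,
\[
(G(\eta)-|D|)\psi=-{\rm Im}\,(\mathcal T_1\mathtt q+\mathcal T_2\bar{\mathtt q}).
\]
By \eqref{kin}, the symmetric operator $G(\eta)$ is bounded from $H^{1/2}$ to $H^{-1/2}$. So $\|\mathtt q\|_{H^{-1/2}}\lesssim\|\psi\|_{H^{1/2}}$, and $G(\eta)-|D|$ maps $H^{1/2}$ to $H^{17}$. By symmetry it also maps $H^{-17}$ to $H^{-1/2}$. Interpolation concludes the proof.
\end{proof}

\end{document}
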